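\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usetikzlibrary{arrows.meta}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathcal{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Critical Parking on Rooted Trees in High-Dimensional Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let every vertex of $\Z^d\times\Z$ point to a uniformly chosen neighbor in the next layer. We treat the vertices of the resulting forest as parking spots and let drivers arrive with density $\alpha$. On a uniformly random labeled tree, parking is exactly solvable and has a phase transition with a square-root singularity. In the lattice, subtrees compete for vertices and no exact solution is known. For $d\geq3$, we prove that there is a critical density $\alpha_c$ at which the mean traffic jumps from a finite value to infinity. For $d\geq11$, we prove that the square-root singularity survives: as $\alpha\uparrow\alpha_c$, the mean length of a driver's search is asymptotic to $a(\alpha_c-\alpha)^{-1/2}$. Additionally, the mean size of the prime component of a spot is asymptotic to $\kappa\alpha_c^2a^2(\alpha_c-\alpha)^{-1}$, where $\kappa$ is the escape probability of simple random walk on $\Z^d$.
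\end{abstract}

\maketitle

\section{Introduction}

Parking functions originate in the 1966 analysis of linear probing by Konheim and Weiss \cite{KW}, in which drivers look for a free spot along a one-way street. Lackner and Panholzer \cite{LP} replaced the street by a rooted tree with edges oriented towards the root. Each vertex holds one car, each driver has a preferred vertex, and the drivers take turns following this procedure:

\begin{enumerate}
\item A driver goes to her preferred vertex and stays there if it is vacant.
\item Otherwise, she follows the edges and takes the first vacant vertex she meets.
\item If she never meets one, she fails to park.
\end{enumerate}

They discovered that this model has a phase transition. If the tree is uniform among rooted trees on $n$ labeled vertices and $\lfloor\alpha n\rfloor$ drivers choose their preferences uniformly, then the probability that all of them park tends to $\sqrt{1-2\alpha}/(1-\alpha)$ for $\alpha\leq 1/2$ and to $0$ for $\alpha>1/2$. King and Yan \cite{KY} identified the building blocks of a parked tree.

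\begin{definition}
An edge is \emph{used} if some driver crosses it. The \emph{prime components} are the connected components of the graph formed by all the vertices and the used edges.
\end{definition}

When all drivers park, each prime component other than a vacant vertex carries a prime parking function, and King and Yan showed that there are $(2j-2)!$ of these on trees with $j$ labeled vertices.

Four quantities describe the approach to the transition at a typical spot of a large tree:
\begin{itemize}
\item $m(\alpha)$, the mean number of drivers who reach the spot;
\item $S(\alpha)$, the mean number of spots examined by one extra driver who prefers it;
\item $\rho(\alpha)$, the asymptotic fraction of vacant spots on the path leading away from it;
\item $\chi(\alpha)$, the mean number of vertices in its prime component.
\end{itemize}
For the uniform tree in the limit $n\to\infty$, with $\alpha<1/2$, they are
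\begin{equation}\label{eq:meanfield}
m=1-\sqrt{1-2\alpha},\qquad S=\frac1{\sqrt{1-2\alpha}},\qquad \rho=\sqrt{1-2\alpha},\qquad \chi=1+\frac{\alpha^2}{1-2\alpha}.
\end{equation}
The first formula is due to Goldschmidt and Przykucki \cite{GP}, who also showed that $m$ jumps to infinity after $1/2$. The next two are $m'$ and $1-m$, and the last comes from the count of King and Yan. We quote \eqref{eq:meanfield} only for comparison.

Many extensions of these results are known. Curien and H\'enard \cite{CH} located the transition on all critical Galton--Watson trees of finite variance, and Contat \cite{Contat} proved that it is sharp. Contat and Curien described the critical window on the uniform tree \cite{CC1} and proved universal exponents for fully parked trees \cite{CC2}. The infinite binary tree is solved in \cite{ACCH}. All of this work rests on exact enumeration or on the independence of disjoint subtrees. This paper asks whether the singularities in \eqref{eq:meanfield} persist when the tree lies in a space of finite dimension, where both tools are lost. We keep the rule that every vertex picks its parent at random, but require the parent to be nearby.

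\begin{definition}
Let $V=\Z^d\times\Z$, and call $\Z^d\times\{t\}$ \emph{layer} $t$. The \emph{out-neighbors} of $(x,t)$ are the $2d$ vertices $(x\pm e_i,t+1)$. In the \emph{lattice forest}, each vertex $v$ independently picks a uniform out-neighbor $\pi(v)$ as its parent. The \emph{route} of $v$ is the path $v,\pi(v),\pi(\pi(v)),\ldots$.
\end{definition}

We write $u\preceq v$ if $v$ is on the route of $u$. The set $T_v=\{u:u\preceq v\}$ is almost surely a finite tree with root $v$. The drivers who prefer each vertex arrive at the times of independent Poisson processes of rate one, and we look at the forest at time $\alpha$. What happens at $v$ depends only on $T_v$, so the procedure is well-defined. Figure \ref{fig:example} gives an example. From now on $m$, $S$, $\rho$ and $\chi$ refer to the origin $o$ of the lattice forest.

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[xscale=.8,every node/.style={circle,draw,inner sep=1pt}]
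\node (a) at (0,0) {$2$}; \node (b) at (2,0) {$0$};
\node (c) at (4,0) {$1$}; \node (d) at (6,0) {$0$};
\node (e) at (1,1) {$1$}; \node (f) at (3,1) {$1$}; \node (g) at (5,1) {$0$};
\node (h) at (2,2) {$0$}; \node (i) at (4,2) {$1$}; \node (j) at (3,3) {$0$};
\foreach \x/\y in {a/e,e/h} \draw[arrows={->[scale=1.5]}] (\x)--(\y);
\foreach \x/\y in {b/e,c/g,d/g,f/h,g/i,h/j,i/j} \draw[arrows={->[scale=1.5]},dashed] (\x)--(\y);
\end{tikzpicture}
\caption{A tree $T_v$ for $d=1$. Each vertex shows how many drivers prefer it. The solid edges are used and form a prime component with three vertices.}
\label{fig:example}
\end{center}
\end{figure}

For $d=1$ this forest is Scheidegger's river network \cite{Scheidegger}, and rainfall on such networks is the motivation for the runoff model of Jones \cite{Jones}. Read layer by layer, our process is also a discrete-time version of the aggregation model with deposition and evaporation of Majumdar, Krishnamurthy and Barma \cite{MKB}. For that model, bounds on the transition point are given in \cite{CRZ}. Simulations in one dimension show exponents different from the mean-field ones, while scaling arguments predict mean-field exponents above two dimensions \cite{MKB,Rajesh,CRZ}. To our knowledge, no critical exponent of this transition has been established in any finite dimension. The lattice parking of \cite{DGJLS,BP} is a different model, in which the drivers perform independent random walks.

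In Section \ref{sec:blocked}, we collect four tools that replace independence. In Section \ref{sec:queue}, we view a route as a queue and prove that the jump found by Goldschmidt and Przykucki occurs in every dimension $d\geq3$.

\begin{theorem}\label{thm:jump}
For $d\geq3$ there is a number $\alpha_c\in[1/2,1)$ with the following properties.
\begin{enumerate}
\item If $\alpha\leq\alpha_c$, then $m(\alpha)<\infty$ and almost surely every driver parks. If $\alpha<\alpha_c$, then $S(\alpha)<\infty$.
\item If $\alpha>\alpha_c$, then $m(\alpha)=\infty$ and with positive probability some driver who prefers $o$ fails to park.
\end{enumerate}
\end{theorem}

A driver who fails to park creates an infinite prime component. In Section \ref{sec:critical}, we show that no infinite component is present at the critical density.

\begin{theorem}\label{thm:critical}
For $d\geq5$ and $\alpha=\alpha_c$, almost surely an extra driver parks and all prime components are finite.
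\end{theorem}

In Section \ref{sec:main}, we prove our main result. Let $\kappa$ be the probability that simple random walk on $\Z^d$ never returns to its starting point.

\begin{theorem}\label{thm:main}
For $d\geq11$ there is a constant $a=a(d)\in(0,\infty)$ such that, as $\epsilon=\alpha_c-\alpha$ decreases to $0$,
\[
m(\alpha_c)-m(\alpha)\sim 2a\,\epsilon^{1/2},\qquad
S(\alpha)\sim a\,\epsilon^{-1/2},\qquad
\rho(\alpha)\sim 2\kappa a\,\epsilon^{1/2},\qquad
\chi(\alpha)\sim \kappa\alpha_c^2a^2\,\epsilon^{-1}.
\]
\end{theorem}

Setting $\kappa=1$, $\alpha_c=1/2$ and $a=1/\sqrt2$ gives the asymptotics of \eqref{eq:meanfield}. Thus the exponents are those of the uniform tree, and the four amplitudes involve only one new constant.

The idea of letting the drivers arrive in time and deriving a differential equation from a single route is due to Curien and H\'enard \cite{CH}. For the uniform tree, it amounts to the exact relations $-\rho'=S$ and $\rho S=1$. We show that in the lattice $-\rho'/S$ and $\rho S$ have positive, finite limits at $\alpha_c$. The main difficulty is that the traffic entering a route is correlated with the moment at which a driver parks. We control this correlation without a small parameter and without the lace expansion that is used for percolation \cite{HS}. Our use of Reimer's inequality follows the work of van den Berg and Kesten on coalescing walks \cite{BK}, and the intersection estimate in Section \ref{sec:two} plays the role of the triangle condition of Aizenman and Newman \cite{AN}. Finally, Section \ref{sec:conclusion} lists what remains open.

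\section{Blocked Spots}\label{sec:blocked}

Throughout, $d\geq3$ and $C$ denotes a positive constant that depends only on $d$ and may change from line to line. If $u$ is $n$ layers below $v$, then $p(u,v)=\PP(u\preceq v)$ is an $n$-step transition probability of simple random walk, and its sum over all such $u$ is $1$. Let $p_n$ be the largest of these probabilities and $q_n=\sum_{j>n}p_j$. Then
\[
p_n\leq C(n+1)^{-d/2}\qquad\text{and}\qquad q_n\leq C(n+1)^{1-d/2}.
\]

Let $Z_s(v)$ be the number of vertices of $T_v$ that are $s$ layers below $v$. This is a martingale in $s$ with mean $1$. While it is positive, it changes value with probability at least $1/(2d)$ at each step, because some vertex of the next layer down has exactly one out-neighbor in $T_v$. It must therefore converge to $0$, which shows that $T_v$ is finite. If $\beta$ is a directed path containing $v$, then
\begin{equation}\label{eq:width}
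\E[Z_s(v)\mid \beta\text{ is a path of the forest}]\leq s+1.
\end{equation}
Indeed, the route of a vertex $x$ counted by $Z_s(v)$ first meets $\beta$ at one of at most $s+1$ vertices $y$, and for each $y$ this has conditional probability at most $p(x,y)$.

Let $A_v$ be the number of drivers who prefer $v$. We call $\omega=(\pi,A)$ the \emph{configuration}.

\begin{definition}
To \emph{block} a set $B\subseteq V$ is to delete the edges leaving $B$, so that a driver who finds a vertex of $B$ occupied disappears. With $B$ blocked, $Y_v^B$ is the number of drivers who reach $v$, and $N_v^B$ is the number of vertices $w$ such that an extra driver who prefers $w$ would reach $v$. We omit $B$ when it is empty.
\end{definition}

Whatever the order of the drivers,
\begin{equation}\label{eq:recursion}
Y_v^B=A_v+\sum_{u\notin B,\ \pi(u)=v}(Y_u^B-1)_+.
\end{equation}
Both $Y^B_v$ and $N_v^B$ are independent of the edges that leave the layer of $v$ or higher layers. They increase when vertices or drivers are added to the tree below $v$. A driver who arrives at time $\alpha'$ acts as an extra driver in the configuration at that time. Hence, for $B$ independent of $\omega$, the Mecke formula for Poisson processes gives
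\begin{equation}\label{eq:mecke}
\E_\alpha Y_v^B=\int_0^\alpha \E_{\alpha'}N_v^B\,d\alpha'.
\end{equation}
By translation invariance, the expected number of vertices from which an extra driver reaches $o$ equals the expected number of vertices that she reaches from $o$. So $\E N_o=S$ and $m(\alpha)=\int_0^\alpha S$.

\begin{prop}\label{prop:block}
If $B\subseteq B'$, then $0\leq Y_v^B-Y_v^{B'}\leq\sum_w Y_w^{B'}$, where the sum is over the vertices $w\neq v$ of $B'\setminus B$ whose route arrives at $v$ without passing through $B$. In particular, for fixed sets and $m<\infty$,
\[
0\leq \E[Y_v^B-Y_v^{B'}]\leq m\sum_{w\in B'\setminus B,\ w\neq v}p(w,v).
\]
\end{prop}

\begin{proof}
Subtract the two versions of \eqref{eq:recursion}. A child $u\notin B'$ contributes between $0$ and $Y_u^B-Y_u^{B'}$, and a child $u\in B'\setminus B$ contributes between $0$ and $Y_u^{B'}+(Y_u^B-Y_u^{B'})$. The first claim follows by induction on the height of $T_v$. For the second, $Y_w^{B'}\leq Y_w$, and $Y_w$ is independent of the route of $w$.
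\end{proof}

Once $B$ is blocked, each vertex of $B$ is the root of a finite tree, and these trees are disjoint. A function of some of these trees and the drivers who prefer them is \emph{increasing} if it does not decrease when vertices or drivers are added.

\begin{prop}\label{prop:negative}
Let $U$ and $U'$ be disjoint finite subsets of a fixed blocked set $B$. If $f$ and $g$ are nonnegative increasing functions of the trees rooted in $U$ and in $U'$ respectively, then $\E[fg]\leq\E[f]\,\E[g]$.
\end{prop}

\begin{proof}
Reimer's inequality \cite{Reimer} states that, in a finite product probability space, the probability that two events are certified by disjoint sets of coordinates is at most the product of their probabilities. By monotone convergence, we may cut the trees at a fixed height and cap the numbers $A_w$. Then $f$ and $g$ depend on finitely many coordinates $(\pi(w),A_w)$, each taking finitely many values. If $f>x$, then every configuration that agrees with $\omega$ on the trees rooted in $U$ also has $f>x$, since it can only enlarge these trees. The same holds for $g>y$ and $U'$. The two certificates are disjoint, so $\PP(f>x,g>y)\leq\PP(f>x)\PP(g>y)$. Now integrate over $x,y\geq0$.
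\end{proof}

For bounds in the other direction, we compare the outside of a tree with a fresh configuration.

\begin{prop}\label{prop:resample}
Let $T=T_x$, where $x$ is a fixed vertex or the vertex of the route of $o$ in a fixed layer. Let $\G$ be the $\sigma$-field generated by the vertices and edges of $T$ and by $(A_w)_{w\in T}$. There is a configuration $\omega'=(\pi',A')$, distributed as $\omega$ and independent of $\G$, such that
\begin{enumerate}
\item $A'=A$ outside $T$;
\item $\pi'=\pi$ at $x$ and outside $T\cup\R$, where $\R=\{w\notin T:\pi'(w)\in T\}$;
\item given $\G$, the pairs $(\pi(w),\pi'(w))$ and the numbers $A'_w$, for $w\in V$, are all independent.
\end{enumerate}
\end{prop}

\begin{proof}
The event that $T$ is a given finite tree prescribes the parents of its non-root vertices and forbids all other vertices to point into it. Given $\G$, the remaining parents are thus independent and uniform among the out-neighbors outside $T$. So we may complete the configuration as follows. Sample $\omega'$ independently, copy it at $\pi(x)$ and outside $T$, and let each vertex of $\R$ choose again among its permitted parents.
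\end{proof}

\begin{prop}\label{prop:twopoint}
If $w$ is $s\geq0$ layers below $v$, then $\E[N_v;\,w\preceq v]\leq (s+1)^2S\,p(w,v)$.
\end{prop}

\begin{proof}
An extra driver who comes to $v$ from $s$ or more layers below must first reach a vertex $x\preceq v$ exactly $s$ layers below. Therefore $N_v\leq\sum_{j<s}Z_j(v)+\sum_xN_x\one_{x\preceq v}$. Condition on the path from $w$ to $v$. Each $N_x$ is independent of this path and of the event $x\preceq v$. By \eqref{eq:width}, the conditional mean of $N_v$ is at most $s(s+1)/2+(s+1)S$, and $S\geq1$.
\end{proof}

\section{Proof of Theorem \ref{thm:jump} via a Queue}\label{sec:queue}

Let $\gamma=(\gamma_t)_{t\in\Z}$ be a directed path with $\gamma_0=o$ whose steps are uniform, independent of each other, and independent of $\omega$. We write $\gamma[r,t)=\{\gamma_j:r\leq j<t\}$. For $-\infty\leq r\leq t$, set
\[
L_{r,t}=Y_{\gamma_t}^{\gamma[r,t)},\qquad L_t=L_{0,t},\qquad \bar L_t=L_{-\infty,t},\qquad \ell=\ell(\alpha)=\E\bar L_0.
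\]
The layers of $\omega$ as seen from $\gamma$, together with the steps of $\gamma$, form an independent and identically distributed sequence. Hence $(\bar L_t)$ is stationary and ergodic. When $m<\infty$, Proposition \ref{prop:block} gives
\begin{equation}\label{eq:memory}
0\leq\E[L_{r,t}-L_{r',t}\mid\gamma]\leq m\,q_{t-r}\qquad\text{for }-\infty\leq r'\leq r\leq t.
\end{equation}

If we overwrite $\pi(\gamma_t)$ by $\gamma_{t+1}$ for all $t\geq0$, the law of $\omega$ and the numbers $L_t$ are unchanged. After this change, $\gamma[0,\infty)$ is the route of $o$ and $L_t$ is the number of drivers who enter this route at $\gamma_t$. Define
\[
Q_t=1+\sum_{j=0}^{t-1}(L_j-1)\qquad\text{and}\qquad\sigma=\min\{t:Q_t=0\}.
\]
The queue $Q_t$ drops by at most one at each step. An extra driver who prefers $o$ reaches $\gamma_t$ exactly when $\sigma>t$, so $S=\E\sigma$. In that case $Q_t$ counts her and the drivers who come to $\gamma_t$ from $\gamma_{t-1}$.

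Let $\lambda_t=\E[L_t\mid\gamma]$, so that $\lambda_t\leq m$. Given $\gamma$, apply Proposition \ref{prop:negative} with $U=\gamma[0,t)$ and $U'=\{\gamma_t\}$. It shows that $\E[L_t;\sigma>t]\leq\E[\lambda_t;\sigma>t]$. Thus, when $m<\infty$,
\begin{equation}\label{eq:wald}
0\leq\E Q_{\sigma\wedge n}\leq1+\sum_{t=0}^{n-1}\E[\lambda_t-1;\,\sigma>t].
\end{equation}

To work with finite quantities, we use a \emph{leaky} version of the model. In it, each vertex is blocked independently with probability $h\in(0,1/2]$, in addition to any set we block ourselves. Define $L_t$, $Q_t$ and $\sigma$ by the same formulas, and write $m_h$ and $\ell_h$ for the new values of $m$ and $\ell$. Propositions \ref{prop:block} and \ref{prop:negative} still hold, with the leak at $w$ included in the coordinate at $w$, and so do \eqref{eq:memory} and \eqref{eq:wald}. By \eqref{eq:mecke}, the functions $m_h$ and $\ell_h$ are Lipschitz in $\alpha$, and almost everywhere
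\begin{equation}\label{eq:leaky}
\ell_h'\leq m_h'=\sum_{t\geq0}(1-h)^t\,\PP(\sigma>t)\leq\min(\E\sigma,1/h).
\end{equation}
As $h\downarrow0$, we have $m_h\uparrow m$ and $\ell_h\uparrow\ell$.

\begin{lemma}\label{lem:compare}
We have $m_h\leq C(1+\ell_h)$ for all $\alpha$ and $h$, and hence $m\leq C(1+\ell)$.
\end{lemma}

\begin{proof}
Fix $n$ with $q_{n-1}\leq1/2$ and let $u=(ne_1,-n)$. Condition on any $\gamma$ with $\gamma_{-n}=(-ne_1,-n)$, an event of probability $(2d)^{-n}$, and block $B=\gamma(-\infty,0)$. A vertex of $B$ can lie in $T_u$ only if it is at least $n$ layers below $u$. Proposition \ref{prop:block} then gives $\E[Y_u^B\mid\gamma]\geq m_h/2$. With probability at least $(4d)^{-n}$, and independently of $Y_u^B$, the route of $u$ goes straight to $o$ and has no leak on the way. In that case $\bar L_0\geq Y_u^B-n$. Therefore $\ell_h\geq(8d^2)^{-n}(m_h/2-n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
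Define $\alpha_c=\sup\{\alpha:\ell(\alpha)\leq1\}$. The function $\ell$ is nondecreasing and left-continuous by \eqref{eq:mecke}, so $\ell(\alpha_c)\leq1$. Since $\ell(\alpha)>\alpha$ for $\alpha>0$, we have $\alpha_c<1$. By \eqref{eq:wald} and \eqref{eq:leaky}, $(1-m_h)m_h'\leq1$ as long as $m_h<1$. Integrating gives $m_h\leq1-\sqrt{1-2\alpha}$ for $\alpha\leq1/2$. So $\ell(1/2)\leq m(1/2)\leq1$ and $\alpha_c\geq1/2$.

By Lemma \ref{lem:compare}, $\int_0^{\alpha_c}S=m(\alpha_c)$ is finite. As $S$ is nondecreasing, it is finite below $\alpha_c$. The expected number of drivers who prefer $o$ and fail to park is $\int_0^\alpha\PP_{\alpha'}(\sigma=\infty)\,d\alpha'$, which is therefore $0$ for $\alpha\leq\alpha_c$. This proves (1).

Now let $\alpha>\alpha_c$, so that $1<\ell\leq\infty$. Since $L_t\geq\bar L_t$, the ergodic theorem shows that $Q_t\to\infty$. Choose $k$ such that $\inf_tQ_t>-k$ with positive probability. Adding $k$ drivers at $o$ raises $Q_1,Q_2,\ldots$ by $k$, and the resulting law is absolutely continuous with respect to the original one. Hence $\PP_\alpha(\sigma=\infty)>0$ and $S(\alpha)=\infty$ for every $\alpha>\alpha_c$. The two integrals above now give (2).
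\end{proof}

\section{Parking at the Critical Density}\label{sec:critical}

In this section $d\geq5$, so that $\sum_nq_n<\infty$. We first show that the queue has no drift at $\alpha_c$, and then that it cannot remain short for long without emptying.

\subsection{The Drift of the Queue}

\begin{lemma}\label{lem:upper}
If $\ell\leq1$, then $\E Q_{\sigma\wedge n}+(1-\ell)\,\E[\sigma\wedge n]\leq C$ for all $n$. The same holds in the leaky model.
\end{lemma}

\begin{proof}
We have $m\leq C$ by Lemma \ref{lem:compare}. Write
\[
\E[\lambda_t-\ell;\,\sigma>t]=(\E\lambda_t-\ell)-\sum_{r=1}^t\E[\lambda_t-\ell;\,\sigma=r].
\]
The first term is at most $mq_t$ by \eqref{eq:memory}. Also by \eqref{eq:memory}, $\lambda_t\geq\E[L_{r,t}\mid\gamma]-mq_{t-r}$. The variable $\E[L_{r,t}\mid\gamma]$ has mean at least $\ell$. It depends only on the steps of $\gamma$ from layer $r$ on, so it is independent of the event $\sigma=r$. Thus $\E[\lambda_t-\ell;\sigma=r]\geq-mq_{t-r}\PP(\sigma=r)$. Summing over $t$ gives
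\[
\sum_{t=0}^{n-1}\E[\lambda_t-\ell;\,\sigma>t]\leq2m\sum_{j\geq0}q_j\leq C,
\]
and the lemma follows from \eqref{eq:wald}.
\end{proof}

\begin{cor}\label{cor:drift}
We have $\ell(\alpha_c)=1$. For $\alpha\leq\alpha_c$, the fraction of vacant spots in $\gamma[0,n)$ converges almost surely to $\rho=1-\ell$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:upper} and \eqref{eq:leaky}, $(1-\ell_h)\ell_h'\leq C$ whenever $\ell_h<1$. So the functions $(1-\ell_h)_+^2$ are Lipschitz in $\alpha$, uniformly in $h$, and their limit $(1-\ell)_+^2$ is continuous. It vanishes for $\alpha>\alpha_c$, and hence at $\alpha_c$.

By \eqref{eq:memory}, $\sum_{t\geq0}(L_t-\bar L_t)$ has finite mean, so the averages of the $L_t$ converge to $\ell$. The number of vacant spots in $\gamma[0,n)$ is $\max_{t\leq n}(1-Q_t)$, which is therefore $(1-\ell)n+o(n)$.
\end{proof}

\subsection{Short Queues}

Let $\PP_k$ and $\E_k$ denote conditioning on $A_o=k$. The next lemma uses only the drivers who prefer a vertex of the route itself, so it is unaffected by correlations in the rest of the traffic.

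\begin{lemma}\label{lem:short}
There is a constant $C_0$ such that, for all $\alpha\geq1/4$ and all integers $k\geq0$ and $s\geq1$,
\[
\sum_{t\geq0}\PP_k(\sigma>t,\ Q_t\leq s)\leq G(s):=C_0s^{9/4}.
\]
By averaging over $k$, the same bound holds for $\PP$.
\end{lemma}

\begin{proof}
Let $X$ be a Poisson variable with mean $\mu\geq4s^2$. If $i\geq\mu-\mu/(4s)$, then $i-s\geq\mu(1-\frac1{2s})$, and so $\PP(X=i)\leq(1-\frac1{2s})^{-s}\PP(X=i-s)\leq2\PP(X=i-s)$. Combining this with the Chernoff bound for $X<\mu-\mu/(4s)$, we get for every integer $J$
\begin{equation}\label{eq:poisson}
\PP(J<X\leq J+s)\leq2\,\PP(X\leq J)+e^{-\mu/(32s^2)}.
\end{equation}

Let $H=\lceil Ms^{9/4}\rceil$, where $M\geq16$ is a constant chosen below, and let $t>H$. The number $X$ of drivers who prefer $\gamma[t-H,t)$ is Poisson with mean $\alpha H\geq4s^2$. Condition on $\gamma$, on the forest, and on all other drivers. This determines $Q_0,\ldots,Q_{t-H}$, and $Q_t=X-J$ for a determined integer $J$.

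If $\sigma>t$ and $Q_t\leq s$, then $\sigma>t-H$, $Q_{t-H}\leq s+H$ and $J<X\leq J+s$. On the other hand, if $X\leq J$, then $\sigma\leq t$. By \eqref{eq:poisson},
\[
\PP_k(\sigma>t,\,Q_t\leq s)\leq2\,\PP_k(t-H<\sigma\leq t)+e^{-Ms^{1/4}/128}\,\PP_k(\sigma>t-H,\,Q_{t-H}\leq s+H).
\]
Let $g(s)$ be the sum in the lemma, restricted to $t\leq n$. Bounding its first $H+1$ terms by $1$, we obtain
\[
g(s)\leq3H+1+e^{-Ms^{1/4}/128}\,g(s+H).
\]
Choose $M$ so large that $e^{-Ms^{1/4}/128}(s+H)^{9/4}\leq1/2$ for all $s\geq1$. Then $b=\sup_sg(s)s^{-9/4}$, which is at most $n+1$, satisfies $b\leq8M+b/2$. So $b\leq16M$ for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Let $1/4\leq\alpha\leq\alpha_c$. By Lemma \ref{lem:upper} and Markov's inequality, $\PP(\sigma>t,Q_t>s)\leq C/s$. Together with Lemma \ref{lem:short}, this gives $n\,\PP(\sigma>n)\leq Cn/s+G(s)$. Taking $s=\lceil n^{4/13}\rceil$, we find
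\begin{equation}\label{eq:tail}
\PP(\sigma>n)\leq Cn^{-4/13}.
\end{equation}
So the extra driver parks. The vertex $\gamma_{\sigma-1}$ that she takes was vacant, so the edge leaving it is not used. The prime component of $o$ thus lies in the finite tree $T_{\gamma_{\sigma-1}}$. By translation invariance, all prime components are finite.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

From now on $d\geq11$, there are no leaks, and $1/4\leq\alpha<\alpha_c$. In particular $m\leq C$ and $S<\infty$. All limits are taken as $\alpha\uparrow\alpha_c$ unless we say otherwise. We find the limits of $(1-\ell)S$, of $\ell'/S$ and of $\chi/S^2$, and then combine them.

\subsection{The Traffic After a Driver Parks}\label{sec:after}

In this subsection, $\gamma[0,\infty)$ is the route of $o$. If the $L_t$ were independent with mean $\ell$, Wald's identity would give $(1-\ell)S=1$. The error is the total excess traffic that enters the route beyond the spot where the extra driver parks. We bound it in terms of the forest alone.

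Let $\G_r$ be the $\sigma$-field of Proposition \ref{prop:resample} for $T=T_{\gamma_r}$. It contains the events $\sigma=r+1$ and $A_o=k$. For $r\geq0$ and $j\geq1$, set
\[
\Delta_{r,j}=\E[L_{r+j}-\ell\mid\G_r].
\]
For $s\geq1$, let $\Xi_{r,s,j}$ be the number of vertices in layer $r-s$ that have an out-neighbor in $T_{\gamma_r}$ and whose route first meets the route of $o$ at $\gamma_{r+j}$. Let
\[
F_{r,s,j}=\Xi_{r,s,j}+p_{s+j}\,Z_s(\gamma_r).
\]

\begin{lemma}\label{lem:geometry}
We have $|\Delta_{r,j}|\leq mq_j+m\sum_{s\geq1}\E[F_{r,s,j}\mid\G_r]$ and $\E F_{r,s,j}\leq Cs\,p_{s+j}$.
\end{lemma}

\begin{proof}
Take $\omega'$ and $\R$ from Proposition \ref{prop:resample}, and use primes for quantities computed in $\omega'$. The vertex $\gamma_r$ has the same route in $\omega$ and in $\omega'$. Let $L'$ be the number of drivers who enter that route at $\gamma_{r+j}$ in $\omega'$. Given $\G_r$, it is distributed as $L_j$, whose mean is within $mq_j$ of $\ell$ by \eqref{eq:memory}.

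Put $B=T\cup\gamma[r,r+j)$, and let $L''=Y_{\gamma_{r+j}}^{B\cup\R}$. This number is the same in both configurations. In $\omega'$ it is also the value obtained by blocking only $B$, because the vertices of $\R$ point into $T$ there. We compare both $L_{r+j}$ and $L'$ with $L''$.

In $\omega$ we have $L_{r+j}=Y^B_{\gamma_{r+j}}$, and $Y_w^{B\cup\R}\leq Y'_w$ for $w\in\R$. By Proposition \ref{prop:block},
\[
0\leq L_{r+j}-L''\leq\sum_{w\in\R}Y'_w\,\one\{\text{the route of $w$ in $\omega$ first meets $\gamma[0,\infty)$ at $\gamma_{r+j}$}\}.
\]
Given $\G_r$, the variable $Y'_w$ has mean $m$. It is independent of the event $w\in\R$ and of the indicator, since these involve only edges leaving the layer of $w$ or higher layers. Every vertex of $\R$ has an out-neighbor in $T$. So the conditional mean of $L_{r+j}-L''$ is at most $m\sum_s\E[\Xi_{r,s,j}\mid\G_r]$.

In $\omega'$, Proposition \ref{prop:block} gives
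\[
0\leq L'-L''\leq\sum_{w\in T\setminus\{\gamma_r\}}Y'_w\,\one\{\text{the route of $w$ in $\omega'$ first meets $\gamma[r,\infty)$ at $\gamma_{r+j}$}\}.
\]
As $\omega'$ is independent of $\G_r$, the conditional mean of the right side is at most $m\sum_sZ_s(\gamma_r)p_{s+j}$. This proves the first claim.

For the second, condition on the route of $o$. By \eqref{eq:width}, $Z_s(\gamma_r)$ has mean at most $s+1$. Likewise, on average there are at most $2ds$ pairs $(w,y)$ with $w$ in layer $r-s$ and $y\in T_{\gamma_r}$ an out-neighbor of $w$. Condition also on the route of $y$. If $w$ is counted by $\Xi_{r,s,j}$, then its route avoids both known routes until it arrives at $\gamma_{r+j}$. This has probability at most $p_{s+j}$.
\end{proof}

\begin{lemma}\label{lem:stopped}
For every $k\geq0$,
\[
\sum_{r\geq0}\sum_{j\geq1}\E_k\big[\,|\Delta_{r,j}|\,;\,\sigma=r+1\big]\leq C.
\]
With $\E$ in place of $\E_k$, the series converges uniformly in $\alpha$.
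\end{lemma}

\begin{proof}
Let $r\geq s$. Since the queue drops by at most one per step, $\sigma=r+1$ implies that $\sigma>r-s$ and $Q_{r-s}\leq s+1$. This last event depends only on the drivers and on the edges leaving layers below $r-s$. The variable $F_{r,s,j}$ depends only on the edges leaving the other layers, as seen from $\gamma_{r-s}$. So the two are independent, under $\PP_k$ as well as under $\PP$. For the $s$ values $r<s$, we simply drop the event $\sigma=r+1$. Lemmas \ref{lem:short} and \ref{lem:geometry} then give
\begin{equation}\label{eq:majorant}
\sum_{r\geq0}\E_k[F_{r,s,j};\,\sigma=r+1]\leq Cs\,p_{s+j}\,\big(s+G(s+1)\big)\leq Cs^{13/4}p_{s+j}.
\end{equation}
The sum of the right side over $s$ and $j$ is at most $C\sum_ss^{17/4-d/2}$, which is finite because $d\geq11$. The terms $mq_j$ of Lemma \ref{lem:geometry} contribute at most $m\sum_jq_j$. This proves the bound.

The estimate \eqref{eq:majorant} also holds for $\E$ and does not depend on $\alpha$. For uniform convergence, it therefore suffices to fix $s$ and $j$ and to bound the terms with $r\geq n$. Since $F_{r,s,j}\leq2(2d)^s$, their total is at most a constant depending on $s$ times $\PP(\sigma>n)$. This tends to $0$ uniformly by \eqref{eq:tail}.
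\end{proof}

\begin{prop}\label{prop:wald}
The product $(1-\ell)S$ converges to a limit $W\in(0,\infty)$. In particular, $S\to\infty$.
\end{prop}

\begin{proof}
For each $n$,
\[
\sum_{t<\sigma\wedge n}(L_t-\ell)=\sum_{t<n}(L_t-\ell)-\sum_{r\geq0,\ j\geq1,\ r+j<n}(L_{r+j}-\ell)\,\one_{\sigma=r+1}.
\]
Take expectations and let $n\to\infty$. Using $\sum_{t<\sigma}L_t=\sigma-1$, $\E\sigma<\infty$ and Lemma \ref{lem:stopped}, we obtain
\begin{equation}\label{eq:identity}
(1-\ell)S=1+\sum_{t\geq0}(\E L_t-\ell)-\sum_{r\geq0}\sum_{j\geq1}\E[L_{r+j}-\ell;\,\sigma=r+1].
\end{equation}
Both series converge absolutely and uniformly in $\alpha$, by \eqref{eq:memory} and Lemma \ref{lem:stopped}. Each term also converges as $\alpha\uparrow\alpha_c$. Indeed, $\ell\to1$ by Corollary \ref{cor:drift}, while each $L_t$ is almost surely equal to its value at $\alpha_c$ eventually and is dominated by that integrable value. So the limit $W$ exists and is finite.

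To see that $W>0$, repeat the calculation under $\PP_k$. The mean of $L_0$ increases by $k-\alpha$, and the means of the other $L_t$ do not change. The first series in \eqref{eq:identity} has nonnegative terms, and Lemma \ref{lem:stopped} bounds the second uniformly in $k$. Hence $(1-\ell)\E_k\sigma\geq k-C$. Fix an integer $k\geq C+1$. Then $(1-\ell)S\geq\PP(A_o=k)$, which is bounded away from $0$ for $1/4\leq\alpha\leq1$.
\end{proof}

\subsection{Two Routes That Meet}\label{sec:two}

We again take $\gamma$ to be independent of $\omega$. By \eqref{eq:mecke}, $\ell$ is the integral of
\[
S^*=\E N_o^{\gamma(-\infty,0)}.
\]
Let $\Pi$ be the number of ordered pairs $(w,w')$ of vertices other than $o$ such that their routes first meet at $o$ and an extra driver from either one would reach $o$.

\begin{prop}\label{prop:kappa}
We have $S^*/S\to\kappa$ and $\E\Pi/S^2\to\kappa$.
\end{prop}

\begin{proof}
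Fix $s\geq1$. Let $\kappa_s$ be the probability that two independent simple random walks with the same starting point are at different sites at times $1,\ldots,s$. Their difference is a simple random walk observed at even times, so $\kappa_s\to\kappa$ as $s\to\infty$. Since $d\geq11$, we also have
\[
\eta_s:=\sum_{j\geq0}(j+1)^4p_{s+j}\longrightarrow0\qquad\text{as }s\to\infty.
\]

Below, $x$ and $x'$ range over layer $-s$. Let $\hat N_x=N_x\one\{Y_x\geq s\}$. If $Y_x\geq s$, then $x$ and the next $s-1$ vertices of its route are occupied, so every extra driver who reaches $x$ continues to layer $0$. On the event $\sigma>t$, at least $Q_t-1$ ordinary drivers reach the vertex in layer $t$ of the route of $o$. Translation invariance and Lemma \ref{lem:short} thus give
\begin{equation}\label{eq:hat}
S-\E\hat N_x\leq\sum_{t\geq0}\PP(\sigma>t,\ Q_t\leq s)\leq G(s).
\end{equation}

We begin with $S^*$. Let $E_x$ be the event that the route of $x$ first meets $\gamma$ at $o$. It is independent of $N_x$ and $Y_x$, and $\sum_x\PP(E_x)=\kappa_s$. We have
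\[
\sum_x\hat N_x\one_{E_x}\one\{T_x\cap\gamma=\emptyset\}\leq N_o^{\gamma(-\infty,0)}\leq\sum_{j<s}Z_j(o)+\sum_xN_x\one_{E_x}.
\]
The vertex $\gamma_{-s-j}$ is independent of $\omega$ and takes each value with probability at most $p_{s+j}$. By Proposition \ref{prop:twopoint},
\[
\sum_x\E[N_x;\ x\preceq o,\ T_x\cap\gamma\neq\emptyset]\leq\sum_xp(x,o)\sum_{j\geq0}p_{s+j}(j+1)^2S\leq\eta_sS.
\]
With \eqref{eq:hat}, this yields
\begin{equation}\label{eq:one}
\kappa_s(S-G(s))-\eta_sS\leq S^*\leq\kappa_sS+s.
\end{equation}

We turn to $\Pi$. For $x\neq x'$, let $g(x,x')$ be the probability that their routes first meet at $o$, and let $g(x,x)=0$. Then $g(x,x')\leq p(x,o)p(x',o)$, and $g$ sums to $\kappa_s$. By Proposition \ref{prop:negative}, $\E[N_xN_{x'}]\leq S^2$ for $x\neq x'$. By Proposition \ref{prop:twopoint}, the pairs with a member above layer $-s$ contribute at most $2\E[N_o\sum_{j<s}Z_j(o)]\leq2s^3S$. Hence
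\[
\sum_{x,x'}g(x,x')\,\E[\hat N_x\hat N_{x'}]\leq\E\Pi\leq\kappa_sS^2+2s^3S.
\]

To bound the left side from below, let $x\neq x'$ and apply Proposition \ref{prop:resample} with $T=T_x$. If the tree $T'_{x'}$ of $\omega'$ is disjoint from $T_x$, then it contains no vertex of $\R$. It is then a subtree of $T_{x'}$ with the same drivers, so $\hat N_{x'}\geq\hat N'_{x'}$. Since $\omega'$ is independent of $T_x$ and its drivers,
\[
\E[\hat N_x\hat N_{x'}]\geq(\E\hat N_x)^2-\sum_w\E[N_x;\,w\preceq x]\ \E[N_{x'};\,w\preceq x'].
\]
Multiply the last sum by $p(x,o)p(x',o)$ and sum over $x$ and $x'$. By Proposition \ref{prop:twopoint}, the vertices $w$ in layer $-s-j$ contribute at most $(j+1)^4S^2\sum_wp(w,o)^2\leq(j+1)^4S^2p_{s+j}$. Therefore
\begin{equation}\label{eq:two}
\kappa_s(S-G(s))_+^2-\eta_sS^2\leq\E\Pi\leq\kappa_sS^2+2s^3S.
\end{equation}

Divide \eqref{eq:one} by $S$ and \eqref{eq:two} by $S^2$. Let $\alpha\uparrow\alpha_c$, so that $S\to\infty$, and then let $s\to\infty$.
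\end{proof}

\subsection{Prime Components}

The number of pairs $\Pi$ determines the mean size of a prime component exactly.

\begin{lemma}\label{lem:prime}
We have $\chi=\PP(Y_o=0)+\E A_o^2+\alpha^2\big(2(S-1)+\E\Pi\big)$.
\end{lemma}

\begin{proof}
Let $K$ be the prime component of $o$, which is finite because $\sigma<\infty$. Unless $K$ is a single vacant vertex, all of its vertices are occupied and no driver enters or leaves it. In that case $\sum_{w\in K}A_w=|K|$. Using translation invariance for the middle equality, we get
\[
\E\Big[A_o\sum_{w\in K}A_w\Big]=\E\big[A_o|K|\big]=\E\sum_{w\in K}A_w=\chi-\PP(Y_o=0).
\]
On the left, the term $w=o$ gives $\E A_o^2$. For $w\neq o$, the Mecke formula shows that $\E[A_oA_w;\,w\in K]$ is $\alpha^2$ times the probability that $w\in K$ after one driver is added at $o$ and one at $w$.

After a driver is added at the start of a directed path, all edges of the path are used if and only if she reaches its end. So the descendants $w$ of $o$ contribute a total probability of $S-1$, and so do its ancestors. Any other $w$ lies in $K$ exactly when the two routes meet and both added drivers reach the first common vertex. Translating that vertex to $o$, we see that these $w$ contribute $\E\Pi$.
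\end{proof}

It remains to integrate the differential equation that these limits provide.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:drift}, $\rho=1-\ell$ tends to $0$ at $\alpha_c$. It is absolutely continuous, and almost everywhere
\[
(\rho^2)'=-2\rho S^*=-2\,(\rho S)\,(S^*/S).
\]
The right side tends to $-2\kappa W$ by Propositions \ref{prop:wald} and \ref{prop:kappa}. Hence $\rho^2\sim2\kappa W\epsilon$. Put $a=\sqrt{W/(2\kappa)}$. Then
\[
\rho\sim2\kappa a\,\epsilon^{1/2}\qquad\text{and}\qquad S\sim W/\rho\sim a\,\epsilon^{-1/2}.
\]
Integrating gives $m(\alpha_c)-m(\alpha)=\int_\alpha^{\alpha_c}S\sim2a\,\epsilon^{1/2}$. Lastly, Lemma \ref{lem:prime} and Proposition \ref{prop:kappa} give $\chi\sim\kappa\alpha_c^2S^2\sim\kappa\alpha_c^2a^2\epsilon^{-1}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

This paper shows that the phase transition of Lackner and Panholzer \cite{LP}, the jump of Goldschmidt and Przykucki \cite{GP}, and the divergence of the prime components of King and Yan \cite{KY} do not depend on exact solvability. They occur with the same exponents in the lattice forest for every $d\geq11$. Our results stop at the critical density and do not reach the predicted range of dimensions. We close with several questions.

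\begin{enumerate}
\item Does Theorem \ref{thm:main} hold for all $d\geq3$? We use $d\geq11$ only to sum \eqref{eq:majorant} and to show that $\eta_s\to0$. Both estimates count whole subtrees, although most of their vertices carry no traffic.

\item In high dimensions, is $\PP(Y_o>k)$ of order $k^{-3/2}$ at $\alpha_c$, and is the density of drivers who fail to park of order $(\alpha-\alpha_c)^2$ just above $\alpha_c$?

\item What are the exponents for $d=1$? In particular, is the mean traffic at the critical density finite?

\item Does $\alpha_c$ tend to $1/2$ as $d\to\infty$?

\item Does Theorem \ref{thm:main} have an analogue for the uniform spanning forest of $\Z^d$, where there are no independent layers and a route is a loop-erased random walk?
\end{enumerate}

\end{document}
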